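\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\X}{{\cal X}}
\newcommand{\cO}{{\cal O}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\fin}{$\quad\diamondsuit$}

\begin{document}
\title{On B\'ezout identities of linear degree\\ for fewnomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that complex Laurent polynomials in $n$ variables, of degree at
most $d$, with at most $k$ terms each and with no common zero in the
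torus, satisfy a B\'ezout identity of degree at most $Cd$, where $C$ is
an explicit function of $n$ and $k$. Nothing is assumed about the zeroes
at infinity. The previous general bounds are of order $d^n$. The
Brian\c con-Skoda theorem and Max Noether's theorem hold with the same
linear bound.
\end{abstract}

\section{Introduction}

Two coprime polynomials of degree at most $d$ in one variable satisfy a
B\'ezout identity with coefficients of degree less than $d$. For
polynomials $F_1,\dots,F_m$ of degree at most $d$ without common zero in
$\C^n$, Macaulay's theorem still provides an identity
\begin{equation}\label{bez}
1=G_1F_1+\dots+G_mF_m
\end{equation}
of degree linear in $d$, as long as there is no common zero at infinity
either. When such zeroes are present, the right order of magnitude is
$d^n$, by the theorems of Brownawell, Koll\'ar and Jelonek
\cite{br,ko,je}.

The toric counterpart of this problem, the Newton Nullstellensatz, asks
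for the supports of the $G_j$ in (\ref{bez}) when the $F_j$ are Laurent
polynomials without common zero in $\T^n=(\C^*)^n$. If there are no zeroes
at infinity in the associated toric variety, it is enough to dilate the
Newton polyhedron of the data by the factor $n+1$; see \cite{cdv} and the
refinements in \cite{tu,dj}. Vidras and Yger \cite{vy} allowed zeroes at
infinity under a properness condition
\begin{equation}\label{proper}
\sum_{j=1}^n |F_j(e^{\zeta_1},\dots,e^{\zeta_n})|\,
e^{-H_{\delta_j}({\rm Re}\,\zeta)}\geq c>0\qquad
(\|{\rm Re}\,\zeta\|\gg 1),
\end{equation}
where $H_{\delta_j}$ is the support function of a polyhedron $\delta_j$.
They extended the residue formula of Jacobi and Khovanskii to such
systems, deduced division formulas, and raised the question of reaching the
general Newton Nullstellensatz in this way.

For arbitrary systems, the known bounds come from intersection theory. They
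involve the volume of the Newton polyhedron (Sombra \cite{so}, Wulcan
\cite{wu}; see also \cite{el,je}) or mixed volumes (Herrero, Jeronimo and
Sabia \cite{hjs}). These volumes can be of order $d^n$ even for
trinomials, and the resulting bounds for the degrees are then of order
$d^n$ at least.

We show here that {\em the volume can be replaced by a function of the
number of terms}. Thus the Nullstellensatz in the torus obeys the
principle of Khovanskii's theory of fewnomials \cite{kh}, although the
number of complex zeroes does not.

Let $F_1,\dots,F_m$ be nonzero Laurent polynomials in $x_1,\dots,x_n$
with complex coefficients. Let $I$ be the ideal they generate and $V^*(F)$
their set of common zeroes in $\T^n$. Let $\Delta$ be the convex hull of
the points $\pm a$, where $a$ runs over the supports of the $F_j$, and let
$H(\alpha)=\max_{a\in\Delta}\langle a,\alpha\rangle$. We fix an integer
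$t$ such that
\begin{quote}
{\em every subfamily of at most $n$ of the $F_j$ involves at most $t$
monomials.}
\end{quote}
If each $F_j$ has at most $k$ terms, then $t=nk$ will do, whatever $m$ is.
Put
\begin{equation}\label{const}
\begin{gathered}
K(n,t)=2^{2t^2+4n}(8n+t+1)^{2t},\\
\kappa=4K(n+1,t+3),\qquad C=C(n,t)=n(\kappa+1).
\end{gathered}
\end{equation}
The Newton polyhedron of a nonzero Laurent polynomial $Q$ is denoted by
$\Delta_Q$.

\begin{theorem}\label{T1}
If $V^*(F)$ is empty, there is an identity (\ref{bez}) in which the $G_j$
have their supports in $(C-1)\Delta$. In particular, for any norm on
$\R^n$, if the exponents of the $F_j$ have norm at most $d$, then those of
the $G_j$ have norm at most $Cd$.

More generally, if $Q$ vanishes on $V^*(F)$, then $Q^C=\sum G_jF_j$ with
the $G_j$ supported in $C\Delta_Q+(C-1)\Delta$.
\end{theorem}

We will also prove the corresponding versions of the Brian\c con-Skoda
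theorem and of Max Noether's theorem. Set $\mu=\min(m,n)$.

\begin{theorem}\label{T2}
Let $Q$ be a nonzero Laurent polynomial. Assume one of the following:

i) $|Q|/\|F\|^{\mu}$ is locally bounded on $\T^n$;

ii) $Q\in I$ and $V^*(F)$ has codimension $m$;

iii) $Q\in I$ and $V^*(F)$ is finite.

\noindent Then $Q=\sum G_jF_j$ with the $G_j$ supported in
$\Delta_Q+(C-1)\Delta$.
\end{theorem}

On the analytic side, every system with finitely many zeroes satisfies an
inequality of the type (\ref{proper}), with a negative weight whose size
relative to $\Delta$ depends only on $n$ and $t$.

\begin{theorem}\label{T3}
If $V^*(F)$ is finite, there is $c>0$ such that, for
$\|{\rm Re}\,\zeta\|$ large enough,
\[
\sum_{j=1}^m|F_j(e^{\zeta_1},\dots,e^{\zeta_n})|\geq
c\,e^{-\kappa H({\rm Re}\,\zeta)}.
\]
\end{theorem}

Two earlier results point in this direction. For binomials, a linear bound
in (\ref{bez}) follows from the Steinitz lemma \cite{gs}, which reorders a
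closed lattice walk so that it stays near its starting point. At points of
the torus, Gabrielov \cite{ga} bounded multiplicities and \L ojasiewicz
exponents of fewnomials in terms of the number of monomials, and the
uniform exponent of $Q$ in Theorem \ref{T1} is a local statement of that
kind. The supports of the $G_j$, however, are governed by the
multiplicities at infinity, and these are not bounded in terms of $n$ and
$t$.

The new ingredient, proved in section 2, compares such a multiplicity with
the orders of the monomials themselves. Suppose that the $F_j$ vanish to
order $b$ along a component at infinity of the exceptional divisor of their
normalized blow-up, and that their monomials have orders between $-h$ and
$h$. Turn around this component through an angle of about $1/h$. The
arguments of the monomials change by a bounded amount, while $F$ winds
about $b/h$ times. We show that each turn produces a local minimum of one
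and the same function, and Khovanskii's theorem limits the number of these
minima.

In section 3 we deduce that the Bochner-Martinelli residue at infinity is
annihilated, and we prove the three theorems. This passage from
multiplicities to division follows Andersson \cite{an2},
Andersson-G\"otmark \cite{ag} and Wulcan \cite{wu}; the use of the
normalized blow-up in such questions goes back to Ein-Lazarsfeld \cite{el}
and Hickel \cite{hi}. In section 4 we obtain bounds of optimal order in
$d$ for the number of terms and the height of a B\'ezout identity, and we
give lower bounds for $C$.

\section{The order of vanishing of a fewnomial system}

We will use the following theorem of Khovanskii \cite[\S 1.4]{kh}.
Consider $N$ equations in $y\in\R^N$, given by real polynomials of degrees
$m_1,\dots,m_N$ in $y$, in $p$ functions $\exp\langle a_i,y\rangle$ and in
$q$ pairs of functions $\sin\langle b_i,y\rangle$,
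$\cos\langle b_i,y\rangle$. The number of nondegenerate solutions in the
region where $|\langle b_i,y\rangle|<\pi/2$ for all $i$ is at most
\begin{equation}\label{khov}
m_1\cdots m_N\,\Big(\sum m_i+q+1\Big)^{p+q}\,2^{\,q+(p+q)(p+q-1)/2}.
\end{equation}
For $N=2n$, $m_i=4$ and $p=q=t$, this number is $K(n,t)$.

For $\alpha\in\Z^n$, $\tau\in\C^*$, $\xi\in\T^n$ and $w\in\C^n$, we write
$\tau^\alpha\xi=(\tau^{\alpha_i}\xi_i)_i$ and $\xi e^w=(\xi_ie^{w_i})_i$.

\begin{lemma}\label{key}
Let $P=(P_1,\dots,P_r)$ be Laurent polynomials supported in a set
$A\subset\Z^n$ with at most $t$ elements. Let $\alpha\in\Z^n$ be nonzero,
let $a_1,\dots,a_{n-1}$ be a basis of $\Z^n\cap\alpha^\perp$, and let $b$
be a positive integer. Let $\xi(\tau,z)\in\T^n$ and
$u(\tau,z)\in\C^r\setminus\{0\}$ be holomorphic near a point $(0,z_0)$ of
$\C\times\C^{n-1}$. Assume that
\begin{equation}\label{arc}
P(\tau^\alpha\xi(\tau,z))=\tau^b\,u(\tau,z)\qquad(\tau\neq0)
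\end{equation}
and that
\begin{equation}\label{imm}
z\mapsto\big(\xi(0,z)^{a_1},\dots,\xi(0,z)^{a_{n-1}},[u(0,z)]\big)
\in\T^{n-1}\times{\bf P}^{r-1}
\end{equation}
is an immersion. Then
\[
b\leq 4K(n,t)\,\max_{a\in A}|\langle a,\alpha\rangle|.
\]
\end{lemma}

\pf {\em Step 1: the limit of the graph.} Let ${\cal Y}$ be the Zariski
closure in $\T^n\times\C^r\times\C$ of
\[
\{(\xi,\ \tau^{-b}P(\tau^\alpha\xi),\ \tau)\ ;\ \xi\in\T^n,\ \tau\in\C^*\},
\]
and let $Y\subset\T^n\times\C^r$ be its fibre over $\tau=0$. The variety
${\cal Y}$ is irreducible, has dimension $n+1$ and is not contained in
$\{\tau=0\}$. Hence $\dim Y\leq n$. For $s\in\C^*$, the map
$(\xi,u,\tau)\mapsto(s^\alpha\xi,s^bu,\tau/s)$ preserves ${\cal Y}$, so
\begin{equation}\label{inv}
(\xi,u)\in Y\iff(s^\alpha\xi,s^bu)\in Y.
\end{equation}
By (\ref{arc}), $Y$ contains the points $(\xi(0,z),u(0,z))$.

Suppose that $Y$ contained the whole line $\{\xi(0,z)\}\times\C\,u(0,z)$
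for every $z$. By (\ref{inv}) it would contain the image of
\[
(s,\lambda,z)\mapsto(s^\alpha\xi(0,z),\ \lambda u(0,z)),\qquad
s,\lambda\in\C^*.
\]
This map is an immersion. Indeed, a tangent vector in the kernel of its
differential has zero $z$-component by (\ref{imm}), and then its other two
components vanish because $\alpha\neq0$ and $u\neq0$. This would give
$\dim Y\geq n+1$. We may therefore fix $z$ so that, with $\xi_0=\xi(0,z)$
and $u_0=u(0,z)$, the algebraic set
\[
\Lambda=\{\lambda\in\C\ ;\ (\xi_0,\lambda u_0)\in Y\}
\]
is finite. By (\ref{inv}), the set
\[
\Phi=\{\varphi\in\R\ ;\ (\xi_0e^{i\varphi\alpha},u_0)\in Y\}
=\{\varphi\in\R\ ;\ e^{-ib\varphi}\in\Lambda\}
\]
is closed and discrete.

{\em Step 2: many local minima.} Put $K=K(n,t)$ and
$h=\max_A|\langle a,\alpha\rangle|$, and suppose that $b>4Kh$. The $K+1$
distinct points
\[
w_l=\frac{2\pi il}{b}\,\alpha,\qquad l=0,\dots,K,
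\]
then belong to
\[
\Omega=\{w\in\C^n\ ;\ |{\rm Im}\,\langle a,w\rangle|<\pi/2
\hbox{ for all }a\in A\}.
\]
Choose disjoint closed balls $B_l\subset\Omega$ centered at the $w_l$,
whose boundaries contain no point $i\varphi\alpha$ with $\varphi\in\Phi$.
For $\rho>0$, let
\[
\Psi_\rho(w)=\big\|\rho^{-b}P(\rho^\alpha\xi_0e^w)-u_0\big\|^2
+{\rm dist}(w,\,i\R\alpha)^2 .
\]

There is $\epsilon>0$ such that $\Psi_\rho\geq\epsilon$ on all the spheres
$\partial B_l$ for all small $\rho$. Otherwise $\Psi_\rho(w)$ would tend
to $0$ along a sequence in which $\rho\to0$ and $w$ tends to a point
$w_\infty$ of one of these spheres. The second term of $\Psi_\rho$ would
give $w_\infty=i\varphi\alpha$ with $\varphi$ real, and the first would
give $(\xi_0e^{w_\infty},u_0)\in Y$. Thus $\varphi\in\Phi$, which was
excluded.

On the other hand, $\min_{B_l}\Psi_\rho$ tends to $0$ with $\rho$. To see
this, take $\tau=\rho e^{2\pi il/b}$, so that $\tau^b=\rho^b$. We have
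$\tau^\alpha\xi(\tau,z)=\rho^\alpha\xi_0e^w$ with
\[
w=w_l+\log(\xi(\tau,z)/\xi_0)\longrightarrow w_l\qquad(\rho\to0),
\]
and (\ref{arc}) gives
$\rho^{-b}P(\rho^\alpha\xi_0e^w)=u(\tau,z)\to u_0$.

We fix $\rho$ so small that
$\min_{B_l}\Psi_\rho<\min_{\partial B_l}\Psi_\rho$ for every $l$.

{\em Step 3: counting.} By Sard's theorem, there are arbitrarily small
real linear forms $\ell$ on $\C^n=\R^{2n}$ such that all critical points
of $\Psi_\rho-\ell$ are nondegenerate. If $\ell$ is small enough, this
function has a local minimum in the interior of each $B_l$. So the system
$d\Psi_\rho=\ell$ has at least $K+1$ nondegenerate solutions in $\Omega$.
Its $2n$ equations are polynomials of degree at most $4$ in the real
coordinates of $w$ and in
\[
e^{{\rm Re}\langle a,w\rangle},\qquad\cos{\rm Im}\,\langle a,w\rangle,
\qquad\sin{\rm Im}\,\langle a,w\rangle\qquad(a\in A).
\]
By (\ref{khov}) there are at most $K$ such solutions, a contradiction.\fin

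\medskip
We now give the geometric meaning of this lemma. Let $\X$ be a smooth
projective toric variety such that $H$ is linear on each cone of its fan,
and let $\X_\infty=\X\setminus\T^n$. Let $D$ be the invariant divisor
attached to $\Delta$ (see \cite{fu}). On the chart $U_\sigma$ of a maximal
cone $\sigma$, the sheaf $\cO(D)$ is generated by a monomial
$x^{a_\sigma}$, where $a_\sigma$ is a vertex of $\Delta$. As $\Delta$ is
symmetric,
\begin{equation}\label{vertex}
\langle a_\sigma,\alpha\rangle=\min_{a\in\Delta}\langle a,\alpha\rangle
=-H(\alpha)\qquad(\alpha\in\sigma).
\end{equation}
The $F_j$ define sections $f_j$ of $\cO(D)$, represented on $U_\sigma$ by
$x^{-a_\sigma}F_j$. Let $\nu:\X^+\to\X$ be the normalized blow-up of the
ideal sheaf they generate, and let $W=\sum r_EE$ be the Cartier divisor
that this ideal defines on $\X^+$. The variety $\X^+$ is the normalization
of the closure of the graph of $[F_1:\dots:F_m]$. It is therefore finite
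over $\X\times{\bf P}^{m-1}$.

For an irreducible component $E$ of $W$, let $v_E$ be the order along $E$,
and put
\[
\alpha_E=(v_E(x_1),\dots,v_E(x_n)),\qquad b_E=\min_jv_E(F_j).
\]
If $\nu(E)$ meets $U_\sigma$, then $\alpha_E\in\sigma$, and (\ref{vertex})
gives
\begin{equation}\label{mult}
v_E(x^{-a_\sigma})=H(\alpha_E),\qquad r_E=b_E+H(\alpha_E).
\end{equation}
We say that $E$ is {\em at infinity} if $\nu(E)\subset\X_\infty$, or
equivalently if $\alpha_E\neq0$.

\begin{prop}\label{rees}
i) If $E$ is at infinity, then $r_E\leq(\kappa+1)H(\alpha_E)$.

ii) If $E$ is not at infinity, then $r_E\leq\kappa\,v_E(Q)$ for every
nonzero Laurent polynomial $Q$ which vanishes on $V^*(F)$.
\end{prop}

\pf We drop the index $E$, and number the $F_j$ so that $v(F_1)=b$. The
coordinates of a chart $U_\sigma$ which meets $\nu(E)$ are monomials $x^a$
with $\langle a,\alpha\rangle\geq0$, and those with
$\langle a,\alpha\rangle>0$ vanish on $E$. Since $E$ is finite over
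$\X\times{\bf P}^{m-1}$, the field $\C(E)$ is algebraic over the subfield
generated by the restrictions to $E$ of
\begin{equation}\label{gens}
x^a\quad(a\in\Z^n\cap\alpha^\perp),\qquad F_j/F_1\quad(v(F_j)=b).
\end{equation}

{\em i)} By (\ref{mult}) we must show that $b\leq\kappa H(\alpha)$, and we
may assume $b>0$. Extract from (\ref{gens}) a transcendence basis of
$\C(E)$. It has $n-1$ elements, so after renumbering the quotients which
occur in it are $F_2/F_1,\dots,F_r/F_1$, with $r\leq n$.

At a general point of $E$, both $\X^+$ and $E$ are smooth. Choose
coordinates $(\tau,z)$ there with $E=\{\tau=0\}$. Then
$x=\tau^\alpha\xi(\tau,z)$ and $(F_1,\dots,F_r)=\tau^bu(\tau,z)$, where
the components of $\xi$ and $u$ are units. The elements of the
transcendence basis are local coordinates on $E$ at a general point, so
(\ref{imm}) is an immersion. The polynomials $F_1,\dots,F_r$ involve at
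most $t$ monomials, with exponents in $\Delta$. Lemma \ref{key} gives
$b\leq4K(n,t)H(\alpha)\leq\kappa H(\alpha)$.

{\em ii)} Here $\alpha=0$ and $b=r_E>0$. We will send $E$ to infinity by
adding one variable. The variety $V=\nu(E)\cap\T^n$ is contained in
$V^*(F)$; let $c$ be its codimension. After renumbering, we may assume that
$x''=(x_{c+1},\dots,x_n)$ is a transcendence basis of $\C(V)$ and that
$z=(F_2/F_1,\dots,F_c/F_1)$ completes it to one of $\C(E)$.

Choose a general point of $E$, with image $p\in V$, and a local equation
$\tau$ of $E$. Then $(\tau,z,x'')$ are coordinates on $\X^+$, the
functions $\tau^{-b}F_1$ and $\tau^{-v(Q)}Q$ are units, and $x''$ is a
system of coordinates on $V$ near $p$. We restrict everything to the slice
$\{x''=p''\}$, which has coordinates $(\tau,z)$. On this slice, $x=p$ when
$\tau=0$.

Let $h\geq1$ be the smallest order in $\tau$ of the functions
$x_1-p_1,\dots,x_c-p_c$, and suppose that it is attained by $x_1-p_1$.
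Since $Q(p)=0$, we have $v(Q)\geq h$. It is thus enough to prove that
$b\leq\kappa h$, and we may assume $b>h$. After moving the base point in
the $z$-direction, $\tau^{-h}(x_1-p_1)$ is a unit. Introduce a new
parameter $y\in\C$ and put
\[
x_0=x_1-p_1-\tau^by .
\]
This is again $\tau^h$ times a unit. Consider the following Laurent
polynomials in the $c+1$ variables $x_0,\dots,x_c$:
\[
P_0=x_1-p_1-x_0,\qquad P_j=F_j(x_1,\dots,x_c,p'')\quad(1\leq j\leq c).
\]
They involve at most $t+3$ monomials. With the weight $(h,0,\dots,0)$ and
the $c$ parameters $(y,z)$, they satisfy (\ref{arc}) for
$u=(y,u_1,u_1z)$, where $u_1=\tau^{-b}F_1$. The map
$(y,z)\mapsto[u]_{\tau=0}$ is an immersion. The only monomial of nonzero
weight is $x_0$, so Lemma \ref{key} gives
$b\leq4K(c+1,t+3)h\leq\kappa h$.\fin

\section{Proof of the Theorems}

\subsection{The inequality at infinity}

\noindent{\bf Proof of Theorem \ref{T3}.} Since $V^*(F)$ is finite, the
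components of $W$ which are not at infinity lie over $V^*(F)$. Let $f_0$
be a local equation of $W$. By (\ref{mult}), Proposition \ref{rees} and
the normality of $\X^+$, the quotient $x^{-(\kappa+1)a_\sigma}/f_0$ is
holomorphic over $U_\sigma\setminus V^*(F)$. Now $|f_0|$ is locally
comparable to $|x^{-a_\sigma}|\,\|F\|$, and $\nu$ is proper. Hence
$|x^{-a_\sigma}|^\kappa/\|F\|$ is locally bounded on
$U_\sigma\setminus V^*(F)$.

The set of points $x=e^\zeta$ with $-{\rm Re}\,\zeta\in\sigma$ is
relatively compact in $U_\sigma$, and on it
$|x^{-a_\sigma}|=e^{-H({\rm Re}\,\zeta)}$ by (\ref{vertex}). These
finitely many sets cover $\T^n$. The inequality therefore holds outside a
neighborhood of $V^*(F)$.\fin

\subsection{The residue at infinity}

Let $Q$ be a nonzero Laurent polynomial. We choose the fan of $\X$ to be
compatible with $\Delta_Q$ as well; the constant in Proposition \ref{rees}
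does not depend on the fan. Let $D_Q$ be the divisor attached to
$\Delta_Q$. For every integer $l\geq0$, the sheaf $\cO(D_Q+lD)$ is
generated by its sections, which are the Laurent polynomials supported in
$\Delta_Q+l\Delta$, and
\begin{equation}\label{van}
H^q(\X,\cO(D_Q+lD))=0\qquad(q\geq1)
\end{equation}
(see \cite[\S\S 3.4, 3.5]{fu}). Put $L=\cO(D_Q+CD)$, and let $\psi$ be the
section of $L$ defined by $Q$. On $U_\sigma$ it is represented by a
regular function times $x^{-Ca_\sigma}$. By (\ref{mult}) and Proposition
\ref{rees},
\begin{equation}\label{order}
v_E(\psi)\geq C\,H(\alpha_E)\geq n\,r_E\qquad
\hbox{for every $E$ at infinity.}
\end{equation}

We recall the properties of the Bochner-Martinelli current \cite{pty}, in
the global form due to Andersson \cite{an1}; they are collected in
\cite[\S 2]{aw} and \cite[\S\S 2, 4]{wu}. Let
${\cal E}=\cO(-D)^{\oplus m}$, with a Hermitian metric. Let $\delta$ be the
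contraction with $f=(f_1,\dots,f_m)$ on $\Lambda{\cal E}$, and let
$\nabla=\delta-\dbar$. This is an antiderivation with $\nabla^2=0$.

\smallskip
(a) There are currents $U=\sum_{k\geq1}U_k$ and $R=\sum_{k=1}^\mu R_k$ on
$\X$ such that $\nabla U=1-R$. Here $U_k$ and $R_k$ take values in
$\Lambda^k{\cal E}$ and have bidegrees $(0,k-1)$ and $(0,k)$. The support
of $R$ is contained in $\{f=0\}$.

(b) On an open set where $\{f=0\}$ has codimension $m$, the current $R$ is
annihilated by the ideal generated by the $f_j$.

(c) If $f_0$ is the canonical section of $\cO(W)$, then
$R_k=\nu_*(\dbar[1/f_0^k]\wedge\gamma_k)$, where $[\ \cdot\ ]$ denotes the
principal value and the forms $\gamma_k$ are smooth.

(d) These currents, as well as principal values and their images under
$\dbar$, are pseudomeromorphic. Such a current $T$ has a restriction
${\bf 1}_ZT$ to any subvariety $Z$, which is pseudomeromorphic and
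supported on $Z$. The operation ${\bf 1}_Z$ is local, fixes the currents
supported on $Z$, commutes with multiplication by smooth forms, and
satisfies ${\bf 1}_Z\nu_*=\nu_*{\bf 1}_{\nu^{-1}(Z)}$. A pseudomeromorphic
$(0,1)$-current supported on a subvariety of codimension at least two is
zero.

\begin{lemma}\label{inf}
One has ${\bf 1}_{\X_\infty}\psi R=0$. If $|Q|/\|F\|^\mu$ is locally
bounded on $\T^n$, then $\psi R=0$.
\end{lemma}

\pf By (c), $\psi R_k=\nu_*(T_k\wedge\gamma_k)$, where
$T_k=\dbar[\nu^*\psi/f_0^k]$ and $k\leq\mu\leq n$. Let $W'$ be the union
of the components of $W$ which are not at infinity. By (\ref{order}) and
normality, $\nu^*\psi/f_0^k$ is holomorphic outside $W'$. Thus
${\bf 1}_{\nu^{-1}(\X_\infty)}T_k$ is supported on
$W'\cap\nu^{-1}(\X_\infty)$, which has codimension at least two. The first
assertion now follows from (d). If $|Q|/\|F\|^\mu$ is locally bounded on
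$\T^n$, then $\nu^*\psi/f_0^k$ has no pole along the components of $W'$
either, and $T_k=0$.\fin

\subsection{Division}

\noindent{\bf Proof of Theorem \ref{T2}.} We first find a smooth section
$g$ of $L\otimes{\cal E}$ such that the form $\phi=\psi-\nabla g$ satisfies
\begin{equation}\label{ann}
\phi\wedge R=0 .
\end{equation}

In case i), $g=0$ works by Lemma \ref{inf}. In case ii), $\psi R$ vanishes
on $\T^n$ by (b), so $\psi R={\bf 1}_{\X_\infty}\psi R=0$, and again $g=0$
works.

In case iii), the hypothesis $Q\in I$ gives a holomorphic section $g_0$ of
$L\otimes{\cal E}$ over $\T^n$ with $\delta g_0=\psi$. Let $\chi$ be a
smooth function with compact support in $\T^n$, equal to $1$ near
$V^*(F)$, and take $g=\chi g_0$. Then
$\phi=(1-\chi)\psi+\dbar\chi\wedge g_0$ vanishes near $V^*(F)$, so that
$\phi\wedge R$ is supported on $\X_\infty$. Near $\X_\infty$ we have
$\phi=\psi$. Hence $\phi\wedge R={\bf 1}_{\X_\infty}\psi R=0$.

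The form $\phi$ is smooth, even and $\nabla$-closed. By (a) and
(\ref{ann}), the current $w=g+\phi\wedge U$ satisfies
\[
\nabla w=(\psi-\phi)+\phi\wedge(1-R)=\psi .
\]
Write $w=w_1+\dots+w_k$, where $w_i$ has bidegree $(0,i-1)$ and values in
$L\otimes\Lambda^i{\cal E}$, and where $k\leq n+1$. The last component
satisfies $\dbar w_k=0$. The bundle $L\otimes\Lambda^k{\cal E}$ is a sum of
copies of $\cO(D_Q+(C-k)D)$, and $C\geq n+1$. So if $k\geq2$, then
(\ref{van}) gives $w_k=\dbar\eta$ for some current $\eta$, and
$w+\nabla\eta$ is a solution with one component fewer.

We thus reach a solution with $k=1$, that is, a holomorphic section $w_1$
of $L\otimes{\cal E}$ with $\delta w_1=\psi$. Its components are sections
of $\cO(D_Q+(C-1)D)$. They are Laurent polynomials $G_j$ supported in
$\Delta_Q+(C-1)\Delta$, and $Q=\sum G_jF_j$.\fin

\medskip
\noindent{\bf Proof of Theorem \ref{T1}.} Suppose that $Q$ vanishes on
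$V^*(F)$. By Proposition \ref{rees} ii), $v_E(Q^C)\geq n\,r_E$ for every
$E$ which is not at infinity. So $Q^C/f_0^\mu$ is holomorphic over $\T^n$,
and $|Q^C|/\|F\|^\mu$ is locally bounded there. We apply Theorem \ref{T2}
i) to $Q^C$, whose Newton polyhedron is $C\Delta_Q$. The first assertion
is the case $Q=1$.\fin

\begin{remark}{\rm
Theorem \ref{T1} holds over every field of characteristic zero, the zeroes
being taken over an algebraic closure. Indeed, the field generated by the
coefficients embeds in $\C$, and the conclusion is the solvability of a
linear system over that field.}
\end{remark}

\section{Some applications and lower bounds}

For data of degree $d$, an identity of degree $d^n$ may involve about
$d^{n^2}$ monomials. For fewnomials, Theorem \ref{T1} lowers this number
to $O(d^n)$. The linear system is then so small that Cramer's rule alone
gives an arithmetic Nullstellensatz of optimal order in $d$. For general
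polynomials, the sharp height bounds rest on arithmetic intersection theory
\cite{kps,dks}.

\begin{corollary}\label{size}
Let $N$ be the number of lattice points of $\Delta$, and let
$M=(2C+1)^nN$. If $V^*(F)$ is empty, there is an identity (\ref{bez}) in
which the $G_j$ have at most $M$ terms altogether.

Suppose moreover that the $F_j$ have integer coefficients, and that their
coefficient vectors have Euclidean norm at most $e^h$. Then
$\gamma=\sum G_jF_j$ for a nonzero integer $\gamma$ and Laurent
polynomials $G_j$ with integer coefficients, supported in $(C-1)\Delta$,
such that $\gamma$ and these coefficients have absolute value at most
$e^{Mh}$.
\end{corollary}

\pf Let $S\subset C\Delta\cap\Z^n$ be maximal among the subsets in which
no difference of two distinct points lies in $\Delta$. The sets
$s+\frac12\Delta$, $s\in S$, are disjoint and contained in
$(C+\frac12)\Delta$. Comparing volumes in the linear span of $\Delta$
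gives $\#S\leq(2C+1)^n$. By maximality,
$C\Delta\cap\Z^n\subset S+(\Delta\cap\Z^n)$. So $C\Delta$ has at most $M$
lattice points.

The polynomials $x^aF_j$ with $a\in(C-1)\Delta$ therefore span a space of
dimension at most $M$, which contains $1$ by Theorem \ref{T1}. Express $1$
in a basis extracted from them. This gives the first assertion. Cramer's
rule and Hadamard's inequality give the second.\fin

\begin{example}{\rm
For fixed $n$ and $t$, both bounds have the right order. Consider
\[
x_1-2,\quad x_2-x_1^d,\quad\dots,\quad x_n-x_{n-1}^d,\quad x_n^d-1,
\]
for which $N\leq(2d+1)^n$. Evaluation at $x_i=2^{d^{i-1}}$ shows that
$2^{d^n}-1$ divides every possible $\gamma$. Also, by Cramer's rule, a
B\'ezout identity with $M'$ terms yields such an integer with
$|\gamma|\leq5^{M'/2}$. So $\log|\gamma|$ and $M'$ are both at least of
order $d^n$.}
\end{example}

Since the exponents do not enter into $C$, the result also applies to
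exponential sums $\sum c_\lambda e^{\langle\lambda,\zeta\rangle}$ with
arbitrary frequencies $\lambda\in\C^s$, with a constant independent of
$s$.

\begin{corollary}
Let $f_1,\dots,f_m$ be exponential sums which involve at most $t$
frequencies altogether, all of norm at most $r$. If they generate the unit
ideal in the ring of exponential sums, then $1=\sum g_jf_j$ with
exponential sums $g_j$ whose frequencies have norm at most $C(t,t)\,r$.
\end{corollary}

\pf The frequencies of the $f_j$ generate a group $\Gamma\simeq\Z^n$ with
$n\leq t$; the case $n=0$ is trivial. An identity $1=\sum g_jf_j$ remains
true if we delete from the $g_j$ the terms whose frequency is not in
$\Gamma$. So the $f_j$, viewed as Laurent polynomials, have no common zero
in $\T^n$. The linear map $\R^n\to\C^s$ which extends $\Z^n\simeq\Gamma$
sends $\Delta$ into the ball of radius $r$, and Theorem \ref{T1}
applies.\fin

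\medskip
The constant must grow exponentially with the dimension. The next example,
a translate of the classical one of Masser and Philippon (see \cite{br}),
shows that the number of terms takes over the role of the degree.

\begin{prop}
For $n\geq2$ and $k\geq3$, there are $n$ Laurent polynomials with at most
$k$ terms each and without common zero in $\T^n$, such that (\ref{bez})
has no solution supported in $c\Delta$ with $c<(k-2)^{n-1}$. In
characteristic $p>0$ and for $n\geq2$, the first assertion of Theorem
\ref{T1} fails for every choice of $C$, already for trinomials.
\end{prop}

\pf For $q\geq1$, take
\[
F_1=x_1-1-x_n,\qquad F_i=x_i-1-(x_{i-1}-1)^q\quad(1<i<n),\qquad
F_n=(x_{n-1}-1)^q .
\]
These have at most $q+2$ terms. The first $n-1$ equations define the curve
$x_i=1+x_n^{q^{i-1}}$, $i<n$, on which $F_n=x_n^{q^{n-1}}$. So there is no
common zero in the torus, and (\ref{bez}) forces $G_n=x_n^{-q^{n-1}}$ on
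this curve. Since $x_1,\dots,x_{n-1}$ are units at $x_n=0$, some monomial
of $G_n$ has exponent at most $-q^{n-1}$ in $x_n$. On $\Delta$, the last
coordinate is at least $-1$. Taking $q=k-2$ proves the first claim. In
characteristic $p$, let $q$ be an arbitrarily large power of $p$; the
$F_j$ then have at most three terms.\fin

\begin{remark}{\rm
Negative exponents cannot be avoided in Theorem \ref{T1}. The original
example of Masser and Philippon consists of one monomial and $n-1$
binomials, and its polynomial B\'ezout identities have degree of order
$d^n$.}
\end{remark}

\begin{remark}{\rm
Two questions are not settled here. The best constant for $k$-nomials lies
between $(k-2)^{n-1}$ and $2^{O(n^2k^2)}$, and we do not determine it; any
improvement of (\ref{khov}) improves $C$ accordingly. Also, we do not know
whether Theorem \ref{T2} holds, with a larger constant, for every $Q\in I$
and with no hypothesis on $V^*(F)$.}
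\end{remark}

\begin{thebibliography}{99}
\bibitem{an1} M. Andersson, Residue currents and ideals of holomorphic
functions, Bull. Sci. Math. 128 (2004), 481-512.
\bibitem{an2} M. Andersson, The membership problem for polynomial ideals in
terms of residue currents, Ann. Inst. Fourier 56 (2006), 101-119.
\bibitem{ag} M. Andersson, E. G\"otmark, Explicit representation of
membership in polynomial ideals, Math. Ann. 349 (2011), 345-365.
\bibitem{aw} M. Andersson, E. Wulcan, Global effective versions of the
Brian\c con-Skoda-Huneke theorem, Invent. Math. 200 (2015), 607-651.
\bibitem{br} W. D. Brownawell, Bounds for the degrees in the
Nullstellensatz, Ann. of Math. 126 (1987), 577-591.
\bibitem{cdv} W. Castryck, J. Denef, F. Vercauteren, Computing zeta
functions of nondegenerate curves, Int. Math. Res. Papers (2006).
\bibitem{dj} C. D'Andrea, G. Jeronimo, Sparse Nullstellensatz, resultants
and determinants of complexes, arXiv:2407.13450.
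\bibitem{dks} C. D'Andrea, T. Krick, M. Sombra, Heights of varieties in
multiprojective spaces and arithmetic Nullstellens\"atze, Ann. Sci. \'Ec.
Norm. Sup. 46 (2013), 549-627.
\bibitem{el} L. Ein, R. Lazarsfeld, A geometric effective Nullstellensatz,
Invent. Math. 137 (1999), 427-448.
\bibitem{fu} W. Fulton, Introduction to toric varieties, Princeton Univ.
Press, 1993.
\bibitem{ga} A. Gabrielov, Multiplicities of Pfaffian intersections, and
the \L ojasiewicz inequality, Selecta Math. 1 (1995), 113-127.
\bibitem{gs} V. S. Grinberg, S. V. Sevast'yanov, Value of the Steinitz
constant, Funct. Anal. Appl. 14 (1980), 125-126.
\bibitem{hjs} M. I. Herrero, G. Jeronimo, J. Sabia, On degree bounds for
the sparse Nullstellensatz, arXiv:1812.05505.
\bibitem{hi} M. Hickel, Solution d'une conjecture de C. Berenstein-A. Yger
et invariants de contact \`a l'infini, Ann. Inst. Fourier 51 (2001),
707-744.
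\bibitem{je} Z. Jelonek, On the effective Nullstellensatz, Invent. Math.
162 (2005), 1-17.
\bibitem{kh} A. G. Khovanskii, Fewnomials, Transl. Math. Monographs 88,
Amer. Math. Soc., 1991.
\bibitem{ko} J. Koll\'ar, Sharp effective Nullstellensatz, J. Amer. Math.
Soc. 1 (1988), 963-975.
\bibitem{kps} T. Krick, L. M. Pardo, M. Sombra, Sharp estimates for the
arithmetic Nullstellensatz, Duke Math. J. 109 (2001), 521-598.
\bibitem{pty} M. Passare, A. Tsikh, A. Yger, Residue currents of the
Bochner-Martinelli type, Publ. Mat. 44 (2000), 85-117.
\bibitem{so} M. Sombra, A sparse effective Nullstellensatz, Adv. in Appl.
Math. 22 (1999), 271-295.
\bibitem{tu} J. Tuitman, A refinement of a mixed sparse effective
Nullstellensatz, Int. Math. Res. Not. (2011), 1560-1572.
\bibitem{vy} A. Vidras, A. Yger, On some generalizations of Jacobi's
residue formula, Ann. Sci. \'Ec. Norm. Sup. 34 (2001), 131-157.
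\bibitem{wu} E. Wulcan, Sparse effective membership problems via residue
currents, Math. Ann. 350 (2011), 661-682.
\end{thebibliography}
\end{document}
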